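\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\bz}{\mathbb Z}
\newcommand{\bq}{\mathbb Q}
\newcommand{\br}{\mathbb R}
\newcommand{\bc}{\mathbb C}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rk}{\operatorname{rk}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{On the joint spectral radius and the growth\\ of groups of integer matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the joint spectral radius of a finite subset of $\GL_d(\bz)$ is either $1$ or at least $1+\exp(-C(\log d)^5)$, where $C$ is an absolute constant. The same lower bound holds for the growth rate of every finitely generated subgroup of $\GL_d(\bz)$ which is not virtually solvable.

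Thus, for integer matrices, the gaps in the Margulis lemma, in the height gap theorem and in the theorem on uniform exponential growth decay at most quasi-polynomially with the dimension.
\end{abstract}

\section{Introduction}\label{intro}

The \emph{joint spectral radius} of a finite set $S$ of $d\times d$ matrices is
$$
\rho(S)=\lim_{n\to\infty}\ \max_{s_1,\dots,s_n\in S}\|s_1\cdots s_n\|^{1/n}.
$$
How close to $1$ can it be, without being equal to $1$, if $S\subset\GL_d(\bz)$?

For one matrix this is the problem of Schinzel and Zassenhaus \cite{SZ}. It was solved by Dimitrov \cite{Dim}: the gap has order $1/d$. For several matrices, some gap depending only on $d$ is given by the Margulis lemma. It underlies the uniform exponential growth of linear groups, due to Eskin, Mozes and Oh \cite{EMO}, in the form proved for discrete groups by Breuillard and Gelander \cite{BG}. Breuillard's height gap theorem \cite{Br1} extends the gap to algebraic entries, and Chen, Hurtado and Lee \cite{CHL} gave a second proof of that theorem. Breuillard has asked whether the height gap is at least $1/(cd^c)$ for some $c$; see \cite[Sec.~4]{CHL}. The estimates which these arguments provide are exponentially small in a power of $d$, or smaller.

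Here we obtain the gap
$$
\exp(-C(\log d)^5)
$$
for all finite subsets of $\GL_d(\bz)$ (Theorem \ref{main}). It follows that if some product of elements of $S$ has an eigenvalue off the unit circle, then so does a product of quasi-polynomial length. We also obtain a quasi-polynomial height gap over number fields of bounded degree.

We then prove the same bound for the growth rate and the isoperimetric constant of subgroups of $\GL_d(\bz)$ which are not virtually solvable (Theorem \ref{growth}). The dependence on $d$ cannot be removed, by examples of Grigorchuk and de la Harpe \cite{GH}. See also Sauer and Schesler \cite{SS} on the decay of growth rates in large dimension.

We do not reach a polynomial bound, and our bound for the height depends on the degree of the field. So Breuillard's question is not answered in full.

The proof has two parts. The first part produces non-trivial group elements $w$ for which the rank of $w-1$ becomes smaller and smaller. It combines escape from subvarieties \cite{EMO} with a device from permutation groups (Babai and Seress \cite{BS}): an element whose order has many prime factors has a power of small support. The exponents needed are very large. They are harmless for an element of finite order, but they can blow up a unipotent part, however small it is. The second part, which is the main new step, excludes unipotent parts. We show that an automorphism of a lattice which is nearly an isometry is periodic on all short vectors (Theorem \ref{periodic}).

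The letters $C,C_0,C_1,\dots$ denote positive absolute constants, and $C$ may change from line to line. We always assume that $d\ge 2$.

\section{Subsets of $\GL_d(\bz)$ with small joint spectral radius}\label{sec:main}

We use two earlier results.

\begin{theorem}[{\cite[Theorem 1]{Dim}}]\label{dim}
A non-zero algebraic integer of degree $n$ which is not a root of unity has a conjugate of absolute value at least $2^{1/(4n)}$.
\end{theorem}

Let $S^k$ be the set of products of $k$ elements of $S$. Let $r(S)$ be the largest absolute value of an eigenvalue of an element of $S$.

\begin{theorem}[{\cite[Theorems 5 and 7]{Br2}}]\label{bochi}
For a finite set $S$ of complex $d\times d$ matrices,
$$
\max_{1\le k\le 2d^3}r(S^k)^{1/k}\ge \frac{\rho(S)}{2^8d^5}.
$$
For matrices over $\bc_p$ one has $\max_{1\le k\le d^2}r(S^k)^{1/k}=\rho(S)$.
\end{theorem}

We also use the observation of Rota and Strang that $\rho(S)$ is the infimum of $\max_{s\in S}\|s\|$ over all norms on the underlying space (see \cite{Br2}).

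\begin{definition}
A Euclidean lattice is a free $\bz$-module $L$ of finite rank with a Euclidean norm $|\cdot|$ on $L\otimes\br$. The distortion of $g\in\GL(L\otimes\br)$ is
$$
c(g)=\log\max\{\|g\|,\|g^{-1}\|\}.
$$
If $L$ has rank $m\ge2$, we put $M=4m^2$ and $\lambda=\log_2M\ge4$.
\end{definition}

We have $c(gh)\le c(g)+c(h)$. Distortion does not increase on passing to an invariant subspace or to a quotient. By Theorem \ref{dim},
\begin{equation}\label{quasi}
g\in\GL(L),\ \ c(g)\le\frac1{6m}\quad\Longrightarrow\quad\text{all eigenvalues of $g$ are roots of unity.}
\end{equation}
The order of each of these roots is at most $M$, so it has at most $\lambda$ prime factors (see the Appendix).

\begin{theorem}\label{periodic}
There is $C_0$ with the following property. Let $L$ be a Euclidean lattice of rank $m\ge2$ whose non-zero vectors have length at least $1$. Let $g\in\GL(L)$ satisfy $c(g)\le\exp(-C_0\lambda^5)$.

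(a) Every $x\in L$ with $|x|\le2$ has a finite orbit under $g$.

(b) If $g$ has finite order, then $c(g^k)\le M^4c(g)$ for all $k\in\bz$.
\end{theorem}

The proof is postponed to Section \ref{sec:periodic}.

Next we pass to a semisimple group, at a polynomial cost.

\begin{lemma}\label{reduction}
Let $S\subset\GL_d(\bz)$ be finite and symmetric, with $1\in S$. Suppose that $\Gamma=\langle S\rangle$ is not virtually solvable. Then there exist a subgroup $\Gamma_1$ generated by a symmetric set $S_1$ with $1\in S_1\subset S^{12d}$, a simple Lie algebra $W$ over $\bq$ of dimension $m\le d^2$, a lattice $L\subset W$, and a homomorphism $\Ad:\Gamma_1\to\GL(L)$ whose image is a Zariski dense subgroup of $G=\Aut(W_\bc)^0$.

Every Euclidean norm on $\br^d$ induces one on $W_\br$ for which $c(\Ad\gamma)\le2c(\gamma)$.
\end{lemma}

\begin{proof}
The image of $\Gamma$ on some composition factor $V$ of $\bq^d$ is not virtually solvable. Its Zariski closure $H$ is reductive and defined over $\bq$, and the derived algebra of its Lie algebra is non-zero. Over $\bc$ this derived algebra has at most $d$ simple ideals. Each of them has at most $6$ outer automorphisms.

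Fix one of these ideals. Let $\Gamma_1$ consist of the elements which preserve it and act on it by inner automorphisms. The index of $\Gamma_1$ is at most $6d$, so it is generated by $S_1=\Gamma_1\cap S^{12d}$. Elements of $\Gamma_1$ are rational matrices. Hence they also preserve every Galois conjugate of the ideal and are inner on it. The sum of these conjugates is $W_\bc$ for a simple Lie algebra $W\subset\End V$ over $\bq$. The closure of the image of $\Gamma_1$ in $H$ contains $H^0$, which maps onto $G$.

The space $V$ inherits a lattice $V_\bz$ and a norm. Take $L=W\cap\End V_\bz$ with the Hilbert--Schmidt norm.
\end{proof}

We can now prove our main result.

\begin{theorem}\label{main}
There are $C_1$ and $C_2$ such that the following holds for every finite set $S\subset\GL_d(\bz)$.

(a) If, for some Euclidean norm, $c(s)\le\exp(-C_1(\log d)^5)$ for all $s\in S$, then the group $\langle S\rangle$ is virtually unipotent.

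(b) Either $\langle S\rangle$ is virtually unipotent and $\rho(S)=1$, or
$$
\rho(S)\ge1+\exp(-C_2(\log d)^5).
$$
\end{theorem}

\begin{proof}
(a) We may assume that $S$ is symmetric and contains $1$. Put $\Gamma=\langle S\rangle$.

Assume first that $\Gamma$ is virtually solvable. On a composition factor of $\bq^d$, the identity component of its Zariski closure is a torus. Let $\chi$ be a weight of this torus and $V_\chi$ its weight space. The stabilizer of $V_\chi$ in $\Gamma$ has index at most $d$, so it is generated by elements of $S^{2d}$. By \eqref{quasi}, their determinants on $V_\chi$ are roots of unity. So the determinant on $V_\chi$ takes finitely many values on the stabilizer, and hence on the torus. This forces $\chi=1$. Thus $\Gamma$ has finite image on every composition factor, and it is virtually unipotent.

It remains to exclude the case when $\Gamma$ is not virtually solvable. Using Lemma \ref{reduction}, we replace $S$ by $\Ad S_1$. Now $\Gamma\subset\GL(L)$ is Zariski dense in $G$, and
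$$
\eta:=\max_{s\in S}c(s)\le\exp(-C_3\lambda^5),
$$
where $C_3$ can be made as large as we wish by the choice of $C_1$. We scale the norm so that a shortest non-zero vector $x_0\in L$ has length $1$.

\medskip
{\bf Step 1.} \emph{Every $g\in\Gamma$ with $c(g)\le\exp(-C_0\lambda^5)$ has finite order.}

The $\Gamma$-invariant subspaces of $W$ are ideals, so $W$ is irreducible. The spans of the sets $S^ix_0$ increase strictly until they fill $W$. So $S^mx_0$ spans $W$. Its elements have length at most $\exp(m\eta)\le2$, and Theorem \ref{periodic}(a) applies to each of them.

\medskip
Let $\mathcal P$ be the set of the first $\lceil4\lambda\rceil$ primes. Their sum is at most $C\lambda^3$.

\medskip
{\bf Step 2.} \emph{There is $N\le\exp(C\lambda^4)$ with the following property. For every $w\in\Gamma\setminus\{1\}$ of finite order there is $h\in S^N$ such that $g=whw^{-1}h^{-1}$ satisfies $\tr g^p\ne\tr g$ for all $p\in\mathcal P$.}

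Consider the function $F(h)=\prod_{p\in\mathcal P}(\tr g^p-\tr g)$ on $G$. The element $w$ lies in a maximal compact subgroup of $G$. That subgroup is connected and has trivial centre, so it contains elements $h$ arbitrarily close to $1$ which do not commute with $w$. For such $h$ the eigenvalues of $g$ are on the unit circle, close to $1$, and not all equal to $1$. Then $\operatorname{Re}\tr g^p<\operatorname{Re}\tr g$ for all $p\in\mathcal P$. So $F$ does not vanish identically on $G$, nor on the dense subgroup $\Gamma$.

Let $\mathcal F$ be the space of functions on $G$ given by polynomials of degree at most $2\sum_{p\in\mathcal P}p$ in the entries of $h$ and $h^{-1}$. It contains $F$, is stable under left translations, and has dimension $N\le\exp(C\lambda^4)$. The subspaces of $\mathcal F^*$ spanned by evaluation at the points of $S^i$ increase strictly with $i$ until they become $\Gamma$-invariant. So a function in $\mathcal F$ which vanishes on $S^N$ vanishes on $\Gamma$. This proves Step 2.

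\medskip
{\bf Step 3.} For $0\le i\le\lambda$ we construct elements $w_i\in\Gamma\setminus\{1\}$ of finite order with
$$
\rk(w_i-1)\le2^{-i}m,\qquad c(w_i)\le(4M^4)^iN\eta .
$$
For $i=\lfloor\lambda\rfloor$ the first inequality gives $w_i=1$, which is the desired contradiction.

Take $C_3$ so large that $4(4M^4)^\lambda N\eta\le\exp(-C_0\lambda^5)$. Let $w_0$ be any element of $S\setminus\{1\}$. Given $w_i$, take $g=w_ihw_i^{-1}h^{-1}$ from Step 2. Then
$$
c(g)\le4(4M^4)^iN\eta,\qquad \rk(g-1)\le2\rk(w_i-1).
$$
By Step 1, $g$ has a finite order $n$. If $p\nmid n$, then $\tr g^p$ is a Galois conjugate of the integer $\tr g$ and so equals it. Therefore every $p\in\mathcal P$ divides $n$.

The rank of $g^{n/p}-1$ is at most the number of eigenvalues of $g$ whose order is divisible by $p$. Each order has at most $\lambda$ prime factors. Hence
$$
\sum_{p\in\mathcal P}\rk(g^{n/p}-1)\le\lambda\rk(g-1)\le2\lambda\rk(w_i-1).
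$$
So for some $p\in\mathcal P$ the element $w_{i+1}=g^{n/p}\neq 1$ has $\rk(w_{i+1}-1)\le\frac12\rk(w_i-1)$. The bound for $c(w_{i+1})$ follows from Theorem \ref{periodic}(b). This proves (a).

\medskip
(b) Suppose that $\log\rho(S)<\delta\le1/d$. Choose a norm on $\br^d$, with unit ball $B$, such that $sB\subset e^\delta B$ for all $s\in S$. Let $E\subset B$ be a centred ellipsoid of maximal volume, and use the Euclidean norm with unit ball $E$.

For $s\in S$ put $T=e^{-\delta}(ss^*)^{1/2}$. Its eigenvalues $t_i$ have product $e^{-\delta d}$. We have $TE=e^{-\delta}sE\subset B$, so $\frac12(1+T)E\subset B$ by convexity. Maximality of $E$ gives $\prod_i\frac12(1+t_i)\le1$, that is,
$$
\prod_i\cosh\left(\tfrac12\log t_i\right)\le e^{\delta d/2}.
$$
Therefore $|\log t_i|\le3\sqrt{\delta d}$, and $c(s)\le4\sqrt{\delta d}$. For $\delta=\exp(-C_2(\log d)^5)$ with $C_2$ large, part (a) shows that $\langle S\rangle$ is virtually unipotent. Then all eigenvalues have absolute value $1$. Theorem \ref{bochi}, applied to $S^n$ with $n\to\infty$, gives $\rho(S)=1$.
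\end{proof}

\begin{corollary}
If a finite set $S\subset\GL_d(\bz)$ generates a group which is not virtually unipotent, then some product of at most $\exp(C(\log d)^5)$ elements of $S$ has an eigenvalue of absolute value greater than $1$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{bochi} to $S^n$, where $n$ is least with $\rho(S)^n>2^8d^5$.
\end{proof}

For a number field $\mathbb K$ of degree $D$ and a finite set $F\subset\GL_d(\mathbb K)$, the normalized height of \cite{Br1} is
$$
\widehat h(F)=\frac1D\sum_vn_v\log^+\rho_v(F).
$$
Here $v$ runs over the places of $\mathbb K$, $n_v$ is the local degree, and $\rho_v$ is the joint spectral radius for the absolute value at $v$ which extends a standard one of $\bq$.

\begin{corollary}
If $\langle F\rangle$ is not virtually solvable, then
$$
\widehat h(F)\ge\exp\left(-C(\log(dD))^5\right).
$$
\end{corollary}

\begin{proof}
Suppose that $\rho_v(F)>1$ at a finite place $v$. An eigenvalue of a product has degree at most $dD$ over $\bq$. So its absolute value at $v$, if greater than $1$, is at least $2^{1/(dD)}$. Theorem \ref{bochi} gives $\log\rho_v(F)\ge(\log2)/(d^3D)$, which is enough.

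Otherwise all eigenvalues of all products are algebraic integers. Regard $\mathbb K^d$ as $\bq^{dD}$, and let $F'$ be the semisimplification of $F$ on this space. The monoid generated by $F'$ has integer traces and spans a semisimple algebra. The trace form on this algebra is non-degenerate, so the $\bz$-span of the monoid is finitely generated. Hence $F'$ consists of integer matrices in a suitable basis.

If one of them has $|\det|\ge2$, then $\rho(F')\ge2^{1/(dD)}$. If not, Theorem \ref{main}(b) applies to $F'$. In both cases we conclude from $\rho(F')\le\max_{v|\infty}\rho_v(F)$.
\end{proof}

\section{Automorphisms of small distortion and their short vectors}\label{sec:periodic}

This section contains the proof of Theorem \ref{periodic}. We put $\eta=c(g)$ and assume that $C_0$ is large, so that in particular $\eta\le M^{-5}$. By \eqref{quasi}, in the Jordan decomposition $g=g_sg_u$ the semisimple part $g_s$ has finite order. Note that $g_s$ and $g_u$ are rational, but they need not preserve $L$.

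We shall construct lattice vectors in two ways. The first construction shows that a non-trivial Jordan block forces the presence of many other cyclotomic factors. The second shows that certain groups of factors must carry a definite share of the length of $x$. An entropy argument then shows that these two conclusions are incompatible.

\subsection{Some general results}\label{subsec:general}

\begin{lemma}\label{perturb}
We have $c(g_s^k)\le M^4\eta$ for all $k\in\bz$, and $\|g_u-1\|\le M^4\eta$.
\end{lemma}

\begin{proof}
In a suitable orthonormal basis of $L\otimes\bc$ we have $g=D(1+U)$, where $D$ is diagonal and unitary and $U$ is strictly upper triangular. The matrix $g^*g-1=U+U^*+U^*U$ has norm at most $3\eta$. Taking its trace, we see that the Hilbert--Schmidt norm satisfies $\|U\|_2^2\le3m\eta\le1/9$. Also
$$
\sqrt2\,\|U\|_2=\|U+U^*\|_2\le3\sqrt m\,\eta+\|U\|_2^2 .
$$
Hence $\|g-D\|\le\|U\|_2\le3\sqrt m\,\eta$.

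Distinct eigenvalues are at distance at least $4M^{-2}$. Integrate the resolvents of $g$ and $D$ over a circle of radius $M^{-2}$ about an eigenvalue. This shows that the two spectral projections differ by at most $2M^2\|g-D\|$. Summing over the eigenvalues, we get
$$
\|g_s^k-D^k\|\le6m^{3/2}M^2\eta\le2M^3\eta\qquad(k\in\bz).
$$
Both claims follow, because $D$ is unitary and $g_u-1=g_s^{-1}(g-g_s)$.
\end{proof}

This proves Theorem \ref{periodic}(b). We turn to (a), and assume that $x\ne0$.

Average $|\cdot|^2$ over the finite group $\langle g_s\rangle$. We obtain a $g_s$-invariant Euclidean norm $|\cdot|_*$, which by Lemma \ref{perturb} is within a factor $2$ of $|\cdot|$. So $|x|_*\le4$, and $|y|_*\ge1/2$ for every non-zero $y\in L$.

Let $\Phi_n$ be the $n$-th cyclotomic polynomial. The minimal polynomial of $g$ on $x$ has the form
$$
f=\prod_{n\in\mathcal N}\Phi_n^{j_n},\qquad j_n\ge1,\quad \mathcal N\subset\{1,\dots,M\}.
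$$
We have to show that all $j_n$ are equal to $1$. Put
$$
R=\bz[t]/(f),\qquad R\otimes\bq=\bigoplus_{n\in\mathcal N}R^{(n)},\qquad R^{(n)}=\bq[t]/(\Phi_n^{j_n}).
$$
With $t$ acting as $g$, the map $a\mapsto ax$ is injective on $R\otimes\bq$ and sends $R$ into $L$. Write $x=\sum x_n$ accordingly. The vectors $x_n$ are orthogonal for $|\cdot|_*$.

\begin{definition}
For a squarefree integer $s\ge1$, let $\omega(s)$ be the number of its prime factors, and put
$$
j(s)=\max\{j_n:\ n\in\mathcal N,\ s\,|\,n\},\qquad
\mu(s)=\sum_{n\in\mathcal N,\ s|n}|x_n|_*^2 .
$$
If $s$ divides no element of $\mathcal N$, we put $j(s)=0$.
\end{definition}

Below, $s$ is always squarefree, and $p$ and $\ell$ are primes. Each $n\in\mathcal N$ has at most $\lambda$ prime factors, so
\begin{equation}\label{mass}
\sum_s\mu(s)\lambda^{-\omega(s)}\le(1+1/\lambda)^\lambda\,|x|_*^2\le50 .
\end{equation}

Let $t=\sigma u$ be the Jordan decomposition in $R\otimes\bq$. On $R^{(n)}$ the element $u-1$ is nilpotent of index exactly $j_n$. Write $\sigma=\prod_p\sigma_p$, where $\sigma_p$ is a power of $\sigma$ whose order is a power of $p$. Let $\varepsilon_s$ be the idempotent of $\bigoplus_{s|n}R^{(n)}$. Then $\varepsilon_s=\prod_{p|s}\varepsilon_p$, and $1-\varepsilon_p$ is the average of the powers of $\sigma_p$.

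An element of $R\otimes\bq$ lies in $R$ if it lies in $R_\ell=R\otimes\bz_\ell$ for every $\ell$. We claim that
\begin{equation}\label{local}
\sigma_p,\ \varepsilon_p\in R_\ell\ \ \text{for }p\ne\ell,\qquad\text{and}\qquad
\tau_\ell:=\sigma_\ell u\in R_\ell .
\end{equation}
Indeed, $u^{\ell^k}\to1$ in the $\ell$-adic topology. So $t^{\ell^{k!}}$ tends to $\sigma'=\prod_{p\ne\ell}\sigma_p$, which therefore lies in $R_\ell$. Each $\sigma_p$ with $p\ne\ell$ is a power of $\sigma'$, and $\tau_\ell=t\sigma'^{-1}$. This gives \eqref{local}.

\subsection{Denominators of the unipotent part}\label{subsec:denominators}

We fix the parameters
$$
\kappa=\exp(405),\qquad K=4\lambda,\qquad A=\kappa\lambda K,\qquad
\Lambda=8A\lambda^2=32\kappa\lambda^4 .
$$

\begin{lemma}\label{denominator}
If $C_0$ is large enough, then every $s$ with $j(s)\ge2$ satisfies
\begin{equation}\label{neighbours}
\Lambda\,j(s)\le\sum_{\ell\nmid s}j(s\ell)+\sum_{p|s}\frac{j(s/p)}{p-1}.
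\end{equation}
\end{lemma}

\begin{proof}
Put $j=j(s)$ and $a=\varepsilon_s(u-1)^{j-1}\ne0$. We have $|\varepsilon_sx|\le2|x|_*\le8$, so Lemma \ref{perturb} gives
\begin{equation}\label{tiny}
|ax|\le8(M^4\eta)^{j-1}.
\end{equation}
We now bound the denominator of $a$ at a prime $\ell$.

Let $s'=s/\gcd(s,\ell)$ and $b=\lfloor\log_\ell M\rfloor$. For $0\le i\le b$, let $B_i$ be the sum of those $R^{(n)}$ for which $s'|n$ and $\ell^i$ is the exact power of $\ell$ dividing $n$. Let $e_i$ be the largest $j_n$ among them, or $0$ if there are none. On $B_i$ we have $\Phi_{\ell^i}(\sigma_\ell)=0$ and $(u-1)^{e_i}=0$.

Let $a_i$ be the component of $(u-1)^{j-1}$ in $B_i$. Then $a$ is the sum of the $a_i$ over the indices $i$ with $e_i=j$, where $i=0$ is omitted if $\ell|s$. Fix such an $i$. By \eqref{local}, the element
$$
\varepsilon_{s'}\,\Phi_{\ell^i}(\tau_\ell)^{j-1}\prod_{h\ne i}\Phi_{\ell^h}(\tau_\ell)^{e_h}
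$$
lies in $R_\ell$. It vanishes on $B_h$ for $h\ne i$. Expanding it in powers of $u-1$ on $B_i$, we find that it equals $\beta(\sigma_\ell)a_i$, where
$$
\beta(t)=\bigl(t\,\Phi'_{\ell^i}(t)\bigr)^{j-1}\prod_{h\ne i}\Phi_{\ell^h}(t)^{e_h}.
$$
Let $\zeta$ be a primitive $\ell^i$-th root of unity, and let $v$ be the valuation on $\bz_\ell[\zeta]$ with $v(\ell)=1$. Since $\tau_\ell a_i=\sigma_\ell a_i$, the ring $\bz_\ell[\tau_\ell]$ acts on $a_i$ through the discrete valuation ring $\bz_\ell[\zeta]$. Therefore $\ell^ka_i\in R_\ell$ for every integer $k\ge v(\beta(\zeta))$.

We have $e_0\le j(s')$, and $e_h\le j(s'\ell)$ for $h\ge1$. In particular $j\le j(s'\ell)$ if $i\ge1$. By \eqref{valuations},
$$
v(\beta(\zeta))\le
\begin{cases}
b\,j(s'\ell)&\text{if } i=0,\\[2pt]
2b\,j(s'\ell)+j(s')/(\ell-1)&\text{if } i\ge1.
\end{cases}
$$
So for $\ell\nmid s$ we can take $k=3b\,j(s\ell)$. For $\ell|s$ we can take an integer $k\le3bj+j(s/\ell)/(\ell-1)$. Since $\ell^b\le M$ and $\omega(s)\le\lambda$, there is an integer $\Delta\ge1$ with $\Delta a\in R$ and
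$$
\log\Delta\le3(\log M)(\Sigma+\lambda j),
$$
where $\Sigma$ is the right hand side of \eqref{neighbours}.

The vector $\Delta ax\in L$ is non-zero, so its length is at least $1$. Using \eqref{tiny}, $j-1\ge j/2$ and $\log M\le\lambda$, we obtain
$$
\frac j2\,(C_0\lambda^5-4\lambda)\le\log8+3\lambda(\Sigma+\lambda j).
$$
For large $C_0$ this implies \eqref{neighbours}.
\end{proof}

\subsection{Integer polynomials of small mean square}\label{subsec:polynomials}

\begin{definition}
A squarefree integer $s$ is good if $j(s)=1$ and every prime $p|s$ satisfies either $j(s/p)=1$ or $p\ge Kj(s/p)$.
\end{definition}

\begin{lemma}\label{share}
Every good $s$ satisfies
\begin{equation}\label{eqshare}
\mu(s)\prod_{p|s}\bigl(Kj(s/p)\bigr)\ge\frac14 .
\end{equation}
\end{lemma}

\begin{proof}
Fix $p|s$ and put $j=j(s/p)$. Let $p^b\le M$ be the order of $\sigma_p$, and let $\Psi=(t^{p^b}-1)/(t-1)$. We choose a polynomial $Q_p$ in the ideal $I=((t-1)^j,\Psi)$ of $\bz[t]$.

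If $j=1$, take $Q_p=t-1$. If $j\ge2$, we use the pigeonhole principle, in the manner of Bloch and P\'olya \cite{BP}. Put $k=\lfloor j\lambda\rfloor+1$. Since $s$ is good, $k\le2j\lambda\le p-1$. There are $2^k>M^j$ polynomials of degree less than $k$ with coefficients $0$ and $1$, while $I$ has index $p^{bj}\le M^j$ by \eqref{index}. So $I$ contains a non-zero polynomial $Q_p$ of degree less than $k$ with coefficients $0,\pm1$.

Let $\xi\ne1$ be a $p^b$-th root of unity. In both cases $Q_p(\xi)\ne0$; in the second case this is because $\deg Q_p<p-1$. Moreover,
\begin{equation}\label{average}
\frac1{\varphi(p^b)}\sum_{c\in(\bz/p^b)^*}|Q_p(\xi^c)|^2\le Kj .
\end{equation}
This is clear in the first case, and it follows from \eqref{meansquare} in the second.

Choose positive integers $c_p$ prime to $p$, and put
$$
a=\varepsilon_s\prod_{p|s}Q_p(\sigma_p^{c_p})\ne0 .
$$
We claim that $a\in R$. By \eqref{local}, it suffices to show that $\varepsilon_sQ_p(\sigma_p^{c_p})\in R_p$ for each $p|s$. Write $Q_p=F\cdot(t-1)^j+F_1\Psi$ with $F,F_1\in\bz[t]$. Then
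\begin{equation}\label{identity}
\varepsilon_sQ_p(\sigma_p^{c_p})=\varepsilon_{s/p}\,F(\tau_p^{c_p})\,(\tau_p^{c_p}-1)^j .
\end{equation}
To see this, consider $R^{(n)}$ with $(s/p)|n$. If $p\nmid n$, then $\tau_p=u$ there and $j_n\le j$, so both sides vanish. If $p|n$, then $j_n=1$ because $j(s)=1$. In this case $\tau_p=\sigma_p$ and $\Psi(\sigma_p^{c_p})=0$ there, and the two sides agree. The right hand side of \eqref{identity} lies in $R_p$ by \eqref{local}. The claim follows.

Thus $ax$ is a non-zero vector of $L$, and $|ax|_*^2\ge1/4$. Let $x=\sum x_\zeta$ be the orthogonal decomposition into eigenvectors of $g_s$ in $L\otimes\bc$. Let $\zeta_p$ be the $p$-primary component of the eigenvalue $\zeta$. Then
$$
|ax|_*^2=\sum_{\zeta:\ s|\operatorname{ord}\zeta}|x_\zeta|_*^2\prod_{p|s}|Q_p(\zeta_p^{c_p})|^2 .
$$
Averaging independently over the $c_p$ and using \eqref{average}, we obtain \eqref{eqshare}.
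\end{proof}

\subsection{Comparison of the two estimates}\label{subsec:entropy}

Suppose that $j(1)\ge2$. Let $\mathcal D\subset\{1,\dots,M\}$ be the set of squarefree $s$ with $j(s)\ge1$. We consider the probability distribution
$$
P(s)=Z^{-1}j(s)A^{-\omega(s)},\qquad s\in\mathcal D,
$$
where $Z$ is the normalizing constant.

We show first that most $s$ are good. Multiply \eqref{neighbours} by $Z^{-1}A^{-\omega(s)}$ and sum over all $s$ with $j(s)\ge2$. An element of $\mathcal D$ can be written as $s\ell$ in at most $\lambda$ ways. So
$$
\Lambda\,P\{s:j(s)\ge2\}\le A\lambda+\frac1A\sum_{p\le M}\frac1{p-1}\le2A\lambda,
$$
and $P\{s:j(s)\ge2\}\le1/(4\lambda)$. If $j(s)=1$ and $s$ is not good, then $s=s'p$ with $p<Kj(s')$. Such $s$ have total probability at most
$$
Z^{-1}\sum_{s'\in\mathcal D}Kj(s')A^{-\omega(s')-1}=\frac KA\le\frac1{4\lambda}.
$$
Thus
\begin{equation}\label{bad}
P\{s\text{ is not good}\}\le\frac1{2\lambda}.
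\end{equation}

We now estimate the entropy $H=-\sum P(s)\log P(s)$ from both sides.

For $p\le M$, let $X_p$ be the indicator of the event $p|s$. These variables determine $s$. The chain rule gives Han's inequality \cite{Han},
$$
H\ge\sum_pH\bigl(X_p\,\big|\,X_\ell,\ \ell\ne p\bigr).
$$
Let $s$ be good and $p|s$. Condition the variables $X_\ell$, $\ell\ne p$, to take their values at $s$. The conditional probability of $X_p=1$ is then at most $P(s)/P(s/p)=1/(Aj(s/p))$. All other contributions to the conditional entropies are non-negative. Therefore
\begin{equation}\label{lower}
H\ge\sum_{s\ \rm good}P(s)\sum_{p|s}\log\bigl(Aj(s/p)\bigr).
\end{equation}

For the upper bound, put $q(s)=\prod_{p|s}(\lambda Kj(s/p))^{-1}$ if $s$ is good, and $q(s)=1/M$ for the other $s\in\mathcal D$. By Lemma \ref{share}, $q(s)\le4\mu(s)\lambda^{-\omega(s)}$ for good $s$. So \eqref{mass} gives $\sum q(s)\le201$. Since $P\log(1/P)\le P\log(1/q)+q$, we deduce with the help of \eqref{bad} that
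\begin{equation}\label{upper}
H\le202+\sum_{s\ \rm good}P(s)\sum_{p|s}\log\bigl(\lambda Kj(s/p)\bigr).
\end{equation}

As $A=\kappa\lambda K$, inequalities \eqref{lower} and \eqref{upper} give
$$
(\log\kappa)\sum_{s\ \rm good}P(s)\,\omega(s)\le202 .
$$
The integer $1$ is not good, because $j(1)\ge2$. So the sum is at least $1/2$ by \eqref{bad}. This contradicts $\log\kappa=405$.

Hence $j(1)=1$. The polynomial $f$ is then a product of distinct cyclotomic polynomials, and $x$ has a finite orbit. Theorem \ref{periodic} is proved.

\section{Growth of subgroups of $\GL_d(\bz)$}\label{sec:growth}

\begin{theorem}\label{growth}
Let $S\subset\GL_d(\bz)$ be finite and symmetric, with $1\in S$. Suppose that $\Gamma=\langle S\rangle$ is not virtually solvable. Then every finite set $B\subset\Gamma$ satisfies
$$
|SB|\ge\bigl(1+\exp(-C(\log d)^5)\bigr)|B| .
$$
In particular, $|S^n|\ge\bigl(1+\exp(-C(\log d)^5)\bigr)^n$ for all $n$.
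\end{theorem}

\begin{proof}
We use a quantitative form of Furstenberg's lemma \cite{Fu} on invariant measures on projective space. Take $\Gamma_1$, $S_1$, $W$, $L$ and $m$ from Lemma \ref{reduction}. Elements of $\Gamma_1$ act on $W$ through $\Ad$, which we omit from the notation.

By Theorem \ref{main}(b), there is $n\le\exp(C(\log d)^5)$ such that $T=S_1^n$ has $\rho(T)\ge2^{17}m^{11}$ on $W$. Put $R=2\sqrt m\,\rho(T)$. By the observation of Rota and Strang and John's ellipsoid theorem, there is a Euclidean norm in which all elements of $T$ have norm at most $R$. We extend it to a Hermitian norm on $W_\bc$.

By Theorem \ref{bochi}, some $g\in T^k$ with $k\le2m^3$ has an eigenvalue of absolute value at least $R^{k/2}$. This eigenvalue occurs on a simple ideal $\mathfrak a$ of $W_\bc$, and $g$ has determinant $1$ on $\mathfrak a$. So among the absolute values of the eigenvalues of $g$ on $\mathfrak a$ there are two consecutive ones, $r_-<r_+$, with $r_+/r_-\ge R^{1/(2m)}$. Let $\mathfrak a=E_-\oplus E_+$ be the corresponding $g$-invariant decomposition.

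Put $\theta=R^{-C_4m^6}$. Let $\Omega\subset\mathbb P(\mathfrak a)$ be the set of lines whose unit vectors are at distance at least $\theta$ from both $E_-$ and $E_+$.

\medskip
{\bf Step 1.} \emph{For $C_4$ large enough, there is $H\subset T^{m^4}$ with $|H|\le m^4$ such that the sets $h^{-1}\Omega$, $h\in H$, cover $\mathbb P(\mathfrak a)$.}

As in Step 2 of Theorem \ref{main}, we can choose such a set $H$ so that the tensors $h\otimes h$, $h\in H$, span the same space as all $\gamma\otimes\gamma$, $\gamma\in\Gamma_1$. Let $\mathcal A\subset\End W$ be the $\bq$-span of $\Gamma_1$. If $H=H_-\cup H_+$, then one of $H_\pm$ spans $\mathcal A$. Otherwise a product of two non-zero linear forms on $\mathcal A$ would vanish on $H$, hence on $\Gamma_1$, and hence on the irreducible variety $G$. This is impossible.

Suppose that $v\in\mathfrak a$ is a unit vector and that no line $\bc hv$, $h\in H$, is in $\Omega$. Divide $H$ according to which of $E_\pm$ the line is close to. We obtain a basis $h_1,\dots,h_r\in H$ of $\mathcal A$, with $r\le m^2$, and a linear form $\phi$ of norm $1$ on $\mathfrak a$, such that $|\phi(h_iv)|\le\theta R^{m^4}$ for all $i$.

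The simple ideals of $W_\bc$ are pairwise non-isomorphic irreducible $\Gamma_1$-modules. So $\mathcal A\otimes\bc$ contains the operator $b$ which is $y\mapsto\phi(y)v$ on $\mathfrak a$ and zero on the other simple ideals. It satisfies $\|b\|\ge1$ and $\tr(h_ib)=\phi(h_iv)$.

The algebra $\mathcal A$ is semisimple, so the integer matrix $(\tr h_ih_j)$ is non-singular. Its entries have absolute value at most $mR^{2m^4}$. Solving for the coordinates of $b$ in the basis $h_i$ by Cramer's rule, we get $\|b\|\le\theta R^{Cm^6}$. For $C_4>C$ this is a contradiction.

\medskip
{\bf Step 2.} \emph{There is $i_0\le Cm^7$ such that $g^i\Omega\cap\Omega=\emptyset$ for all $i\ge i_0$.}

Consider an operator $a$ in dimension at most $m$, with $\|a\|\le R^k$ and spectral radius $r\ge R^{-k}$. Write it as a diagonal plus a strictly triangular matrix in an orthonormal basis. Expanding the $i$-th power, we get $\|a^i\|\le r^i(2iR^{2k})^m$.

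Apply this to $g$ on $\mathfrak a/E_+$ and to $g^{-1}$ on $\mathfrak a/E_-$. For a unit vector $v$ at distance at least $\theta$ from $E_-$, we obtain
$$
\frac{\operatorname{dist}(g^iv,E_+)}{|g^iv|}\le\theta^{-1}R^{-i/(2m)}(2iR^{2k})^{2m}.
$$
The right hand side is less than $\theta$ for all $i\ge Cm^7$.

\medskip
{\bf Step 3.} Let $B$ be non-empty, and write $|SB|=(1+\delta)|B|$. Then $|\gamma B\setminus B|\le l\delta|B|$ for $\gamma\in S^l$. The group $\Gamma_1$ acts freely on $\Gamma$ by left multiplication, so there is a $\Gamma_1$-equivariant map $\Gamma\to\mathbb P(\mathfrak a)$. Let $\nu$ be the image of the uniform probability measure on $B$. With $\delta'=12dn\delta$, we have $|\nu(\gamma X)-\nu(X)|\le l\delta'$ for all $\gamma\in T^l$ and all sets $X$.

By Step 2, the sets $g^{li_0}\Omega$ with $0\le l<2m^4$ are disjoint. So
$$
\nu(\Omega)\le\frac1{2m^4}+2m^4i_0k\delta'.
$$
By Step 1, $1\le m^4(\nu(\Omega)+m^4\delta')$. Together these give $\delta'\ge m^{-C}$, and therefore $\delta\ge\exp(-C(\log d)^5)$.
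\end{proof}

\section{Appendix: Some facts about roots of unity}\label{appendix}

We collect the standard facts used above.

The Euler function satisfies $\varphi(n)\ge\sqrt{n/2}$. So a root of unity of degree at most $m$ has order at most $2m^2\le M$. The arguments of two distinct such roots differ by at least $2\pi/M^2$, and the distance between them is at least $4/M^2$.

Let $v$ be the $\ell$-adic valuation with $v(\ell)=1$. A root of unity $\xi$ of order $\ell^a>1$ has $v(1-\xi)=1/\varphi(\ell^a)$. Let $\zeta$ have order $\ell^i$, with $i\ge0$, and let $h\ne i$. Factoring $\Phi_{\ell^h}$, we get $v(\Phi_{\ell^h}(\zeta))=\varphi(\ell^h)/\varphi(\ell^{\max\{h,i\}})$. Differentiating $t^{\ell^i}-1$, we see that $\Phi'_{\ell^i}(\zeta)$ divides $\ell^i$. Thus
\begin{equation}\label{valuations}
v(\Phi'_{\ell^i}(\zeta))\le i,\qquad
v(\Phi_{\ell^h}(\zeta))\le1\ \ (h\ne i),\qquad
v(\Phi_1(\zeta))\le\frac1{\ell-1}\ \ (i\ge1).
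\end{equation}

Let $\Psi=(t^{p^b}-1)/(t-1)$. In the basis of powers of $t-1$, multiplication by $\Psi$ on $\bz[t]/((t-1)^j)$ is triangular, with diagonal entries $\Psi(1)=p^b$. Hence
\begin{equation}\label{index}
\bigl|\bz[t]/((t-1)^j,\Psi)\bigr|=p^{bj}.
\end{equation}

Finally, let $\xi\ne1$ be a $p^b$-th root of unity and let $0<|n|<p$. The average of $\xi^{cn}$ over $c\in(\bz/p^b)^*$ is $-1/(p-1)$ if $\xi$ has order $p$, and it is $0$ otherwise. Let $Q=\sum q_it^i$ be a real polynomial of degree less than $p$. The average of $|Q(\xi^c)|^2$ is then $(p\sum q_i^2-Q(1)^2)/(p-1)$ in the first case and $\sum q_i^2$ in the second. In both cases
\begin{equation}\label{meansquare}
\frac1{\varphi(p^b)}\sum_{c\in(\bz/p^b)^*}|Q(\xi^c)|^2\le2\sum_iq_i^2 .
\end{equation}

\end{document}
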